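\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}\newcommand{\vf}{\varphi}
\newcommand{\musrb}{\mu_{\mathrm{SRB}}}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Equilibrium states without sparse recurrence]{Equilibrium states of Sinai billiards without sparse recurrence: uniqueness and exponential mixing}
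\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite horizon Sinai billiards on the two-torus, with no assumption on the recurrence to grazing collisions. For the collision map, we prove that a piecewise H\"older potential has a unique equilibrium state whenever its pressure exceeds its maximal ergodic average. This measure is Bernoulli, has full support and has exponential decay of correlations. In particular, the measure of maximal entropy is exponentially mixing on every table. An example shows that the inequality cannot be dropped. For the billiard flow we prove that it always holds, so that every H\"older potential has a unique equilibrium state, which is Bernoulli. The main tool is an exponential bound on the minimal forbidden words of the billiard subshift, which gives a spectral gap.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Billiards and equilibrium states}

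Let $Q$ be obtained from the two-torus by removing finitely many disjoint convex scatterers whose boundaries are $C^3$ and have positive curvature. We always assume \emph{finite horizon}: every trajectory has a non-tangential collision. Let $\phi_t$ be the billiard flow and $T$ the collision map on $M=\partial Q\times[-\pi/2,\pi/2]$, with coordinates $(r,\vf)$. The free flight time $\tau$ satisfies $0<\tau_{\min}\le\tau\le\tau_{\max}<\infty$. Tangential collisions count as collisions. Put
\[
\cS_0=\{|\vf|=\pi/2\},\qquad \cS_{\pm n}=\bigcup_{i=0}^nT^{\mp i}\cS_0,\qquad M'=M\smallsetminus\bigcup_{n\in\Z}\cS_n .
\]
An invariant measure is \emph{adapted} if $\log d(\cdot,\cS_{\pm1})$ is integrable. Given $\vf_0<\pi/2$ and $n_0\ge1$, let $s_0$ be the largest proportion of collisions with $|\vf|>\vf_0$ among $n_0$ consecutive collisions. One can arrange that $s_0<1$.

Baladi and Demers \cite{BD} proved that $T$ has a unique measure of maximal entropy under the \emph{sparse recurrence} condition $h_*>s_0\log2$, where $h_*>0$ is the topological entropy. Under a stronger condition, Demers and Korepanov \cite{DK} proved polynomial decay of correlations for this measure, and super-polynomial decay for tables of bounded complexity. Carrand \cite[Theorem~1.2]{Ca1} treated piecewise H\"older potentials $g$ with
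\begin{equation}\label{eq:old}
P_*(g)-\sup g>s_0\log2 ,
\end{equation}
where $P_*$ is the pressure. Assuming also that $g$ has small oscillation, or satisfies his ``small singular pressure'' conditions, he showed that the equilibrium state is unique, Bernoulli, adapted and fully supported. Baladi, Carrand and Demers \cite{BCD} deduced that the flow has a unique measure of maximal entropy if $h_{\rm top}(\phi_1)\tau_{\min}>s_0\log 2$.

Three later results do not need sparse recurrence. Lima, Obata and Poletti \cite{LOP} showed that at most one equilibrium state is adapted. Carrand \cite{Ca2} proved existence when $P_*(g)>\sup g$. Climenhaga and Day \cite{CD} proved that on every table the map has a unique measure of maximal entropy, which is mixing; they leave the Bernoulli property open. Whether this measure mixes exponentially is Problem~8.1 in the survey of Demers and Liverani \cite{DL}.

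\subsection{Statement of main results -- Organization of the paper}

Let $\cM_{-k}^n$ be the set of connected components, called \emph{cells}, of $M\smallsetminus(\cS_{-k}\cup\cS_n)$. A bounded Borel function $g$ on $M$ is \emph{piecewise H\"older} if it is H\"older on each cell of $\cM_0^1$. With $S_ng=\sum_{i<n}g\circ T^i$, set
\[
P_*(g)=\lim_{n\to\infty}\frac1n\log\sum_{B\in\cM_0^n}\sup_Be^{S_ng},\qquad
\beta(g)=\lim_{n\to\infty}\frac1n\sup_MS_ng .
\]
As in one-dimensional dynamics \cite{IR,LR}, we call $g$ \emph{hyperbolic} if $P_*(g)>\beta(g)$. By \cite[Theorem~2.1]{Ca1}, our $P_*(g)$ is the pressure of \cite{Ca1} under \eqref{eq:old}. Since $\beta(g)\le\sup g$, condition \eqref{eq:old} implies hyperbolicity. An \emph{equilibrium state} maximizes $h_\mu(T)+\int g\,d\mu$ among all $T$-invariant Borel probability measures. We write $\cN_\ve$ for the $\ve$-neighbourhood.

\begin{theorem}\label{thm:map}
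On any finite horizon table, let $g$ be piecewise H\"older and hyperbolic.
\begin{enumerate}
\item[(i)] $g$ has a unique equilibrium state $\mu_g$, and $h_{\mu_g}(T)+\int g\,d\mu_g=P_*(g)$. This measure is Bernoulli, has full support, and $\mu_g(M')=1$.
\item[(ii)] For each $\alpha\in(0,1)$ there are $C,c>0$ such that, for all piecewise $\alpha$-H\"older $\psi_1,\psi_2$ and all $n\ge0$,
\[
\Big|\int\psi_1\cdot\psi_2\circ T^n\,d\mu_g-\int\psi_1\,d\mu_g\int\psi_2\,d\mu_g\Big|\le Ce^{-cn}|\psi_1|_{C^\alpha}|\psi_2|_{C^\alpha}.
\]
\item[(iii)] For each piecewise H\"older $\psi$, the function $t\mapsto P_*(g+t\psi)$ is real analytic near $0$.
\item[(iv)] If $0<\gamma s_0\log2<2(P_*(g)-\beta(g))$ and $k\in\Z$, then $\mu_g(\cN_\ve(\cS_k))\le C_{k,\gamma}|\log\ve|^{-\gamma}$ for $\ve<1/2$. In particular, $\mu_g$ is adapted if $P_*(g)-\beta(g)>\frac12s_0\log2$.
\end{enumerate}
\end{theorem}

The potential $g=0$ is hyperbolic. So on every table the measure of maximal entropy of $T$ is Bernoulli and exponentially mixing, which answers \cite[Problem~8.1]{DL}. For the flow no hypothesis is left.

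\begin{theorem}\label{thm:flow}
On any finite horizon table, every H\"older function $f$ on $Q\times\mathbb S^1$ has a unique equilibrium state for the billiard flow. It is Bernoulli and has full support. It is the suspension of $\mu_g$, where $g(x)=\int_0^{\tau(x)}(f(\phi_tx)-p)\,dt$ and $p$ is the pressure of $f$; this potential $g$ is always hyperbolic. In particular, the flow has a unique measure of maximal entropy.
\end{theorem}

For the map, the statement without hypothesis is false.

\begin{theorem}\label{thm:example}
There are a finite horizon table and a smooth potential $g$ on $M$ with $P_*(g)=\beta(g)$ and with two distinct ergodic equilibrium states. One of them is carried by a grazing periodic orbit.
\end{theorem}

Two questions remain open. First, we do not know whether the measure of maximal entropy is always adapted; by (iv) it is adapted if $h_*\ge\frac12\log2$. Second, the example uses a periodic orbit that regular orbits cannot follow. If one considers only measures carried by $M'$, our proof needs only $P_*(g)>\beta'(g)$, where $\beta'$ is defined like $\beta$ with the supremum over $M'$. We do not know whether this weaker inequality can fail.

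In Section~\ref{sec:cells} we code $T$ by a subshift, essentially as in \cite{CD}. Section~\ref{sec:count} contains the key estimate, Proposition~\ref{prop:key}: the words that are minimal obstructions to continuing a given past have exponentially small weight. It refines the comparison of long and short pieces in \cite{BD,Ca1}. Other conditions under which few obstructions lead to good thermodynamics appear in \cite{Cl,Pav}. In Section~\ref{sec:operator} we deduce a spectral gap on a space defined by atomic decompositions, a device used for expanding maps in \cite{AS}. Theorem~\ref{thm:map} is proved in Section~\ref{sec:measure}, Theorem~\ref{thm:flow} in Section~\ref{sec:flow}, and Theorem~\ref{thm:example} in Section~\ref{sec:example}.

\section{Cells, Coding and Topological Pressure}\label{sec:cells}

This section describes the shape of the cells and sets up the coding. The letters $C,c$ denote positive constants that may change from line to line.

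\subsection{The shape of cells}

When convenient, we lift sets to the universal cover of $M$, which is a union of strips $\R\times[-\pi/2,\pi/2]$. Only boundedly many lifts of a cell or arc will meet the region under consideration, and we absorb this number into the constants.

Let $a_0=(\kappa_{\max}+1/\tau_{\min})^{-1}$ and $a_1=1/\kappa_{\min}$, where $\kappa_{\min},\kappa_{\max}$ are the extreme curvatures of the scatterers. A \emph{u-function} is a function $h(\vf)$ whose difference quotients lie in $[a_0,a_1]$. A \emph{u-arc} is a graph $r=h(\vf)$ over an interval. A \emph{u-strip of width $\eta$} is a set $\{|r-h(\vf)|\le\eta\}$. Using $-h$ gives s-functions, s-arcs and s-strips. The \emph{height} of a connected set is the length of its projection to the $\vf$-axis. A segment is \emph{nondecreasing} if $\Delta r\,\Delta\vf\ge0$ along it. The map $(r,\vf)\mapsto(r,-\vf)$ conjugates $T$ to $T^{-1}$ and exchanges u and s, so every statement has a \emph{time reversal}.

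We use the following standard facts from \cite[Chapters~2 and~4]{CM}.
\begin{itemize}
\item[(B1)] There is $\Lambda>1$ such that, if $n\ge1$ and $V$ is a u-arc or a nondecreasing segment disjoint from $\cS_n$, then $T^nV$ is a u-arc of length at least $c\Lambda^n|V|$.
\item[(B2)] For $n\ge1$, $\cS_n$ is the union of $\cS_0$ and finitely many s-arcs of height $\pi$, at least one in each component of $M$ (continuation of singularities). The set $\cS_0\cap T^{-n}\cS_0$ is finite.
\item[(B3)] At most $Kn$ cells of $\cM_0^n$ contain a given point in their closure (linear complexity, \cite[Lemma~5.2]{Ch}).
\item[(B4)] On each cell of $\cM_0^1$, the function $\tau$ is $\frac12$-H\"older, and
\[
d(Tx,Tx')\le C\min\{d(x,x')^{1/2},\ d(x,x')/\cos\vf(Tx)\}.
\]
\end{itemize}
The inequality in (B4) holds because $\sin\vf(Tx)$ is a Lipschitz function of the incoming line, and the direction of this line together with $\vf(Tx)$ determines the collision point in a Lipschitz way.

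Cells of $\cM_0^n$ and $\cM_{-n}^0$ are called \emph{future} and \emph{past} cells of depth $n$.

\begin{lemma}\label{lem:shape}
A lifted future cell of depth $n\ge1$ has the form
\[
B=\{\vf\in I_B,\ f_-(\vf)<r<f_+(\vf)\},
\]
where $I_B$ is an open interval and $f_\pm$ are s-functions with $f_+-f_-\le C\Lambda^{-n}$ on $I_B$. If $A$ is a lifted past cell of depth $k\ge1$, then $A\cap B$ is connected and has diameter at most $C\Lambda^{-\min(k,n)}$.
\end{lemma}

\begin{proof}
Each lifted arc from (B2) lies to the left or to the right of $B$. Let $f_-$ be the maximum of the former and $f_+$ the minimum of the latter. Then $B$ is a component of $\{f_-<r<f_+\}$. Applying (B1) to horizontal segments bounds $f_+-f_-$.

Similarly $A=\{\vf\in I_A,\ h_-<r<h_+\}$ with u-functions $h_\pm$. For $\vf\in I_A\cap I_B$, the horizontal slice of $A\cap B$ is an interval, nonempty exactly when $f_-<h_+$ and $h_-<f_+$. By monotonicity these inequalities define an interval of values of $\vf$, of length at most $C\Lambda^{-\min(k,n)}$.
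\end{proof}

Taking convex combinations of $f_\pm$, we see that each point of $B$ lies on an s-arc in $B$ defined over all of $I_B$. Also, a u-arc or nondecreasing segment with endpoints in $B$ lies in $B$.

\subsection{Coding}

Our alphabet is $\cA=\cM_{-1}^1$. For a word $w=w_0\dots w_{n-1}$, let $M_w=\bigcap_iT^{-i}w_i$. Let $L_n$ be the set of words of length $n$ with $M_w\ne\emptyset$, and let $L=\bigcup_{n\ge0}L_n$.

For $w\in L_n$ with $n\ge1$, the set $M_w$ is a single cell of $\cM_{-1}^n$ (cf.\ \cite[Lemma~3.3]{BD}). Indeed, write $w=w_0w'$. By induction and Lemma~\ref{lem:shape}, $M_{w'}$ lifts to $A\cap B$, where $A$ is a past cell of depth one and $B$ is a future cell. The past cell $Tw_0$ has exactly one lift in $A$. The set $TM_w$ lifts to the intersection of this lift with $B$, which is connected. It follows that
\[
A_w=T^nM_w\quad\text{and}\quad B_w=T^{-1}M_w
\]
are a past cell and a future cell of depth $n+1$. They consist of the points with itinerary $w$ at times $-n,\dots,-1$ and at times $1,\dots,n$, respectively. By (B3) and compactness, after enlarging $K$, there is a decreasing sequence $\delta_n>0$ with the following property:
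\begin{equation}\label{eq:small}
\begin{gathered}
\text{a set of diameter at most $\delta_n$ meets $A_w$, $B_w$ or $M_w$}\\
\text{for at most $Kn$ words $w\in L_n$.}
\end{gathered}
\end{equation}

Let $(X,\sigma)$ be the two-sided subshift with language $L$. For $x\in X$, let $\pi(x)$ be the point of $\bigcap_n\overline{T^nM_{x_{-n}\dots x_n}}$. By Lemma~\ref{lem:shape}, $\pi$ is H\"older. On the dense set $X'$ of itineraries of points of $M'$, it is a bijection onto $M'$ that conjugates $\sigma$ to $T$. Moreover $x\in X'$ unless $\pi(\sigma^nx)\in\cS_{-1}\cup\cS_1$ for some $n$.

A piecewise H\"older function $g$ lifts to a H\"older function $\hat g$ on $X$: evaluate at $\pi(x)$ the continuous extension of $g$ from the letter $x_0$. Define
\[
G(w)=\sup_{M_w}e^{S_{|w|}g},\qquad G(\emptyset)=1,\qquad Z_n=\sum_{w\in L_n}G(w),\qquad G_n=\max_{w\in L_n}G(w).
\]
The \emph{weight} of a set of words is the sum of $G$ over it. For $uv\in L$ we have $G(uv)\le G(u)G(v)\le CG(uv)$. The number $P_*(g)=\lim\frac1n\log Z_n$ is the topological pressure of $\hat g$ on $X$, and $\beta'(g)=\lim\frac1n\log G_n$.

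In Sections~\ref{sec:count}--\ref{sec:measure} we subtract a constant from $g$ and assume
\begin{equation}\label{eq:standing}
P_*(g)=0>\beta'(g).
\end{equation}
Thus $1\le Z_n=e^{o(n)}$, while $G_n$ decays exponentially. The stronger inequality $P_*(g)>\beta(g)$ is used only together with the next lemma.

\begin{lemma}\label{lem:singular}
An invariant probability measure $m$ carried by $M\smallsetminus M'$ has zero entropy, so $h_m(T)+\int g\,dm\le\beta(g)$.
\end{lemma}

\begin{proof}
Almost every orbit visits $\cS_0$, and by recurrence it does so at least twice. By (B2), $m$ is carried by a countable set.
\end{proof}

\section{Counting and Gluing Lemmas}\label{sec:count}

We first show that an orbit is rarely near an end of its past or future cell, and deduce the key estimate. We then prove a gluing lemma, which does not involve the potential.

\subsection{Minimal forbidden words}

Given $\delta>0$, a point $x$ of a past or future cell $A$ is \emph{at an end of $A$} if $\vf(x)$ is within $\delta$ of an endpoint of $I_A$. For $u\in L$, possibly empty, let $\cD_n(u)$ be the set of $v\in L_n$ with the following property. Some point $x$ has itinerary $uv$ at times $-|u|,\dots,n-1$, and $T^tx$ is at an end of $A_{uv_0\dots v_{t-1}}$ for at least $n/4$ values of $t\in[1,n-1]$.

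\begin{lemma}\label{lem:count}
There are $\delta,c,C>0$ such that $\cD_n(u)$ has weight at most $Ce^{-cn}$ for all $u$ and $n$. The time reversal holds with the same constants.
\end{lemma}

\begin{proof}
By \eqref{eq:standing} we can fix $N$ with $2Z_N(2KNG_N)^{1/5}\le e^{-1}$. In particular $2KNG_N\le1$. The points at an end of $A_w$ form two sets of diameter at most $C(\delta+\Lambda^{-|w|})$. Choose $\delta$ and $R$ so that this is at most $\delta_N$ when $|w|\ge R$. By \eqref{eq:small}, at a time $t\ge R$ when the orbit is at an end, the preceding letters leave at most $2KN$ possibilities for the next $N$ letters.

Let $n$ be large and $v\in\cD_n(u)$. One residue class modulo $N$ contains at least $(n/4-R-N)/N$ such times in $[R,n-N]$. Cut $v$ along this class into $m=n/N+O(1)$ blocks of length $N$, leaving boundedly many letters at each side. At least $m/5$ blocks start at a time when the orbit is at an end. Fix the class and the set of these blocks, and sum over the blocks from the last to the first. Each of the selected blocks contributes at most $2KNG_N$, and every other block at most $Z_N$. The total is at most
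\[
CN\,2^mZ_N^m(2KNG_N)^{m/5}\le CNe^{-m}.
\]
The reversed statement has the same proof.
\end{proof}

Fix this $\delta$. Call a nonempty word $w$ \emph{long} if $A_w$ has height at least $\delta$. If $w$ is not long, every point of $A_w$ is at an end. Hence, for all $u\in L$,
\begin{equation}\label{eq:short}
\sum\{G(v): v\in L_n,\ uv\in L,\ \text{no $uv_0\dots v_t$ with $0\le t<n$ is long}\}\le Ce^{-cn}.
\end{equation}

Write $v^-$ for $v$ without its last letter. For $u\in L$, let
\[
\cE(u)=\{v\in L:\ uv^-\in L,\ uv\notin L\}.
\]

\begin{proposition}\label{prop:key}
There are $C,c>0$ such that $\cE(u)\cap L_n$ has weight at most $Ce^{-cn}$ for all $u\in L$ and $n\ge1$.
\end{proposition}

\begin{proof}
Let $v\in\cE(u)\cap L_n$. We claim that, for large $n$, either $v^-\in\cD_{n-1}(u)$ or $v$ belongs to the time-reversed exceptional set for the empty word. The proposition then follows from Lemma~\ref{lem:count}.

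Suppose that neither holds. Choose $x$ with itinerary $uv^-$ at times $-|u|,\dots,n-2$, and choose $y\in M_v$. Let $R$ be a large constant. There is $t\in[R,n-R]$ such that $T^tx$ is not at an end of $A=A_{uv_0\dots v_{t-1}}$ and $T^ty$ is not at an end of $B=B_{v_{t+1}\dots v_{n-1}}$. Lift both points to one lift of the letter $v_t$, and lift $A$ and $B$ through them. The two points are $C\Lambda^{-R}$-close by Lemma~\ref{lem:shape}.

The cell $A$ contains a u-arc through $T^tx$, and $B$ contains an s-arc through $T^ty$. Both arcs extend by $\delta$ in height on each side of these points. Their slopes differ by at least $2a_0$, so they intersect if $R$ is large enough. The intersection point lies in the past and future cells of depth one that contain our lift of $v_t$. By Lemma~\ref{lem:shape} it lies in $v_t$. Its itinerary therefore contains $uv$, contradicting $uv\notin L$.
\end{proof}

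\subsection{Gluing}

The next lemma is a variant of the Cantor rectangle arguments of \cite[Chapter~7]{CM}. Its extension to non-monotone paths is needed in Section~\ref{sec:flow}.

We recall four classical estimates. Let $W$ be a short straight u-arc in one homogeneity strip, and let $m_W$ be arclength on $W$. Let $r_n(x)$ be the distance from $T^nx$ to the endpoints of its homogeneous component in $T^nW$. Let $r^s(x)$ be the distance from $x$ to the endpoints of its local stable manifold. The following hold with $C$ independent of $W$; see \cite[Chapter~5]{CM}, in particular Theorem~5.52 and \S5.12, and \cite[Theorem~7.31]{CM}.
\begin{itemize}
\item[(G1)] $m_W(r^s<\ve)\le C\ve$.
\item[(G2)] If $|W|\ge\ell$ and $n\ge n(\ell)$, then $m_W(r_n<\ve)\le C\ve|W|$.
\item[(G3)] On each homogeneous component of $T^nW$, the density of $T^n_*m_W$ varies by a factor at most $C$.
\item[(G4)] $T^n_*m_W/|W|$ converges weakly to the smooth invariant measure $\musrb$, uniformly over $|W|\ge\ell$.
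\end{itemize}

\begin{lemma}\label{lem:glue}
For each $\vf_1<\pi/2$ there is $c_0>0$ with the following property. Call a continuous path $\Gamma\subset\{|\vf|\le\vf_1\}$ \emph{u-flat} if it lies in a u-strip of width $c_0\diam\Gamma$, and define \emph{s-flat} likewise. For every $\rho>0$ there is $N$ such that, if $\Gamma$ is u-flat, $\Gamma'$ is s-flat, both have diameter at least $\rho$, and $n\ge N$, then $T^n(\Gamma\smallsetminus\cS_n)$ meets $\Gamma'$.
\end{lemma}

\begin{proof}
Let $\ve,\zeta>0$ be small constants, depending only on the table.

\emph{Step 1: a nearby segment.} A u-function on $[0,1]$ has a point of differentiability. So on some subinterval $I$ it differs from its chord by less than $\zeta|I|$. This condition is open, and u-functions form a compact set modulo constants, so $|I|$ can be bounded below uniformly. Also, $\{|\vf|\le\vf_1\}$ meets only finitely many homogeneity strips.

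By rescaling, if $c_0$ is small we obtain a short straight u-arc $W$ in one homogeneity strip, over an interval $I$ with $|I|\ge c(\vf_1)\diam\Gamma$, with the following property. A subpath of $\Gamma$ runs from the bottom to the top of the parallelogram $\Pi$ formed by the points at horizontal distance at most $2\zeta|I|$ from $W$. Let $W^*$ be the set of points of $W$ whose stable manifold joins the two sides of $\Pi$ parallel to $W$. By (G1), $m_W(W\smallsetminus W^*)\le C\zeta|W|$.

\emph{Step 2: good points.} Call $p\in T^nW$ \emph{good} if its homogeneous component contains, on each side of $p$, a point of $T^nW^*$ at a distance between $\ve$ and $2\ve$ along the component. If $p$ is not good and is $2\ve$ away from the endpoints, then one of its two translates by $\ve$ along the component is outside $T^nW^*$. By (G2) and (G3), for large $n$ the points that are not good have $T^n_*m_W$-measure at most $C(\ve+\zeta)|W|$. We fix $\ve,\zeta$ so that this is at most $|W|/8$.

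Let $p$ be good, and let $x_1,x_2\in W^*$ be the preimages of the two points above. They lie in one future cell $B$ of depth $n$, and so do their stable manifolds. The part of $\Pi$ between these manifolds is a union of segments parallel to $W$ with endpoints in $B$. It therefore lies in $B$. It contains a subpath of $\Gamma$ joining the two manifolds. The image of this subpath lies in the past cell $T^nB\ni p$, and its endpoints are $C\Lambda^{-n}$-close to $T^nx_1$ and $T^nx_2$. So $T^n(\Gamma\smallsetminus\cS_n)$ contains a path that lies in a u-strip of width $C\Lambda^{-n}$ containing $p$, and covers all heights within $c\ve$ of $\vf(p)$.

\emph{Step 3: crossing.} Partition $M$ into finitely many rectangles of diameter much smaller than $c\ve$. By (G4), for $n$ large in terms of $\rho$, the measure $T^n_*m_W/|W|$ gives each rectangle at least half of its $\musrb$-measure. So the rectangles without good points have total $\musrb$-measure at most $1/4$. The same holds for $\Gamma'$ and $T^{-n'}$, for all large $n'$. Some rectangle thus contains a good point of each kind. The two corresponding paths traverse the quadrilateral in which their strips intersect, between different pairs of opposite sides. Hence they meet, which proves the lemma for the time $n+n'$.
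\end{proof}

\begin{corollary}\label{cor:glue}
{\rm(a)} For each $\delta'>0$ there is $N$ such that, if $A_u$ and $B_v$ have height at least $\delta'$ and $n\ge N$, then $uzv\in L$ for some $z\in L_n$.

{\rm(b)} For each nonempty $v\in L$ there are $N$ and $\delta'>0$ such that every long word $u$ has an extension $uzv\in L$ with $|z|=N$ and with $A_{uzv}$ of height at least $\delta'$.
\end{corollary}

\begin{proof}
(a) The cells contain a u-arc and an s-arc of height $\delta'/2$ in $\{|\vf|\le\pi/2-\delta'/4\}$. Apply Lemma~\ref{lem:glue} to these arcs.

(b) By Lemma~\ref{lem:glue}, for some $n$ the open set $O=T^{-n}B_v\smallsetminus\cS_n$ meets every closed u-arc of height $\delta/2$ in $\{|\vf|\le\pi/2-\delta/4\}$. These arcs form a compact family, so each has a subarc in $O$ whose length is bounded below uniformly. Take such an arc in $A_u$. The image of its subarc under $T^{n+|v|+1}$ is a u-arc in some $A_{uzv}$ with $|z|=n+1$. By (B1) its height is bounded below.
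\end{proof}

\section{The Banach Space $\cB$ and the Transfer Operator $\cL$}\label{sec:operator}

We construct a conformal measure on the one-sided subshift $X^+$, and then prove that the transfer operator has a spectral gap.

Extend $\hat g$ to a H\"older function on the full shift over $\cA\cup\{*\}$, where $*$ is a new symbol. By Sinai's lemma \cite[Lemma~1.6]{Bo}, it is cohomologous to a H\"older function $g^+$ of the coordinates $x_n$, $n\ge0$. For a one-sided function $\psi$, put $|\psi|_\theta=\sup|\psi|+\sup_n\theta^{-n}\mathrm{var}_n\psi$. Here $\mathrm{var}_n\psi$ is the largest oscillation of $\psi$ on a cylinder of length $n$. We fix $\theta<1$ so that this norm is finite for $g^+$ and for the one or two other H\"older functions used in a given argument. The functions $e_u(y)=\exp S_{|u|}g^+(uy)$ satisfy
\[
cG(u)\le e_u\le|e_u|_\theta\le CG(u).
\]
Let $[v]\subset X^+$ be the cylinder of $v$, and let $F(u)=\{y\in X^+:uy\in X^+\}$. Then
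\begin{equation}\label{eq:follower}
X^+\smallsetminus F(u)=\bigsqcup_{v\in\cE(u)}[v].
\end{equation}
The transfer operator and its iterates are
\[
\cL^nf(y)=\sum_{u\in L_n}e_u(y)\one_{F(u)}(y)f(uy).
\]

\subsection{The conformal measure}

\begin{lemma}\label{lem:nu}
There is a probability measure $\nu$ on $X^+$ with $\int\cL f\,d\nu=\int f\,d\nu$ for all $f\in L^1(\nu)$. In particular $\nu[uv]\le CG(u)\nu[v]$ and $\nu[u]\le CG(u)$.
\end{lemma}

\begin{proof}
We use Patterson's construction \cite{Pat}. Identify $w\in L$ with $w{*}{*}\cdots$. For $s>0$, let $\nu_s$ be the probability measure giving $w$ a mass proportional to $e^{-s|w|}e_w({*}{*}\cdots)$. The normalizing sum is finite, and it tends to infinity as $s\downarrow0$. So a weak limit $\nu$, as $s\downarrow0$, is carried by $X^+$. For continuous $\psi$,
\[
\int_{\{x\text{ starts with }u\}}\psi\,d\nu_s=e^{-s|u|}\int_{\{y\in L:\,uy\in L\}}e_u(y)\psi(uy)\,d\nu_s(y).
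\]
In particular, the words starting with $v$ have $\nu_s$-mass at most $CG(v)$. The words $y\in L$ with $uy\notin L$ are those with a prefix in $\cE(u)$, and this prefix is unique. By Proposition~\ref{prop:key}, $\cE(u)$ has finite weight. We can therefore pass to the limit by dominated convergence. With \eqref{eq:follower} we get $\int_{[u]}\psi\,d\nu=\int_{F(u)}e_u\,\psi(u\,\cdot)\,d\nu$, which proves the lemma.
\end{proof}

Thus $\cL$ is a positive contraction of $L^1(\nu)$. Let $Y$ be the set of $y\in X^+$ such that $B_w$ has height at least $\delta$ for every nonempty prefix $w$ of $y$.

\begin{lemma}\label{lem:Y}
We have $\nu(Y)>0$, and $\nu$-almost every point has infinitely many long prefixes. If $A_w$ has height at least $\delta'$ and $n\ge N(\delta')$, then
\begin{equation}\label{eq:lower}
\cL^{|w|+n}\one_{[w]}\ge c(n)G(w)\one_Y,\qquad\text{and hence}\qquad\nu[w]\ge c(\delta')G(w).
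\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\sigma^ty\notin Y$ for all $0\le t<n$. Then for all large $m$, each $B_{y_t\dots y_{n+m-1}}$ with $0\le t<n$ has height less than $\delta$. By the time reversal of \eqref{eq:short} and Lemma~\ref{lem:nu}, the set of such $y$ has measure at most $\sup_m\sum_{v\in L_m}\nu[v]\,Ce^{-cn}$. This is less than $1$ for large $n$. So $\int_Y\cL^t1\,d\nu=\nu(\sigma^{-t}Y)>0$ for some $t$, whence $\nu(Y)>0$.

By \eqref{eq:short}, almost every point of $[u]$ has a long prefix of length greater than $|u|$. This gives the second claim.

For \eqref{eq:lower}, let $y\in Y$ and apply Corollary~\ref{cor:glue}(a) to $w$ and each prefix of $y$. Since $L_n$ is finite, one word $z\in L_n$ works for all prefixes. Then $wzy\in X^+$, and $e_{wz}(y)\ge c(n)G(w)$.
\end{proof}

\subsection{Norm estimates}

Fix $\kappa>0$ smaller than the constant $c$ of Proposition~\ref{prop:key}, with $\theta e^\kappa<1$. Put $\omega(v)=e^{\kappa|v|}G(v)$. Let $\cB$ be the space of complex functions $f\in L^1(\nu)$ for which
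\[
\|f\|=\inf\Big\{\sum_{v\in L}|c_v|\,\omega(v):\ f=\sum_{v\in L}c_v\one_{[v]}\text{ in }L^1(\nu)\Big\}
\]
is finite. Since $\nu[v]\le C\omega(v)$, this is the quotient of a weighted $\ell^1$ space by a closed subspace. So $\cB$ is a Banach space, continuously and densely embedded in $L^1(\nu)$. To bound on $\cB$ an operator that is continuous on $L^1(\nu)$, it suffices to bound the image of each $\one_{[v]}$ in terms of $\omega(v)$.

\begin{lemma}\label{lem:norms}
We have $\|\psi f\|\le C|\psi|_\theta\|f\|$. For $uv\in L$,
\begin{equation}\label{eq:LY}
\|\cL^{|u|}\one_{[uv]}\|\le CG(u)\,\omega(v)\le Ce^{-\kappa|u|}\omega(uv).
\end{equation}
\end{lemma}

\begin{proof}
Choose a point $y_w$ in each $[w]$. Then
\[
\psi\one_{[v]}=\psi(y_v)\one_{[v]}+\sum_{z\ne\emptyset,\ vz\in L}\big(\psi(y_{vz})-\psi(y_{vz^-})\big)\one_{[vz]}.
\]
This has norm at most $|\psi|_\theta\,\omega(v)(1+\sum_{m\ge1}\theta^{m-1}e^{\kappa m}Z_m)$, and the series converges.

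Next, $\cL^{|u|}\one_{[uv]}=e_u\one_{F(u)}\one_{[v]}$. By \eqref{eq:follower} applied to $uv$,
\[
\one_{F(u)}\one_{[v]}=\one_{[v]}-\sum_{z\in\cE(uv),\ vz\in L}\one_{[vz]}.
\]
By Proposition~\ref{prop:key}, this has norm at most $\omega(v)(1+\sum_{z\in\cE(uv)}\omega(z))\le C\omega(v)$. Multiplying by $e_u$ gives \eqref{eq:LY}.
\end{proof}

\subsection{The spectral gap}

\begin{theorem}\label{thm:gap}
For real $\chi$ with $|\chi|_\theta<\infty$, the operator $f\mapsto\cL(e^{i\chi}f)$ is bounded on $\cB$ and has essential spectral radius at most $e^{-\kappa}$. There are $\vartheta<1$ and $\xi\in\cB$, with $\xi\ge0$, $\cL\xi=\xi$ and $\int\xi\,d\nu=1$, such that
\begin{equation}\label{eq:gap}
\Big\|\cL^nf-\xi\int f\,d\nu\Big\|\le C\vartheta^n\|f\|\qquad(f\in\cB,\ n\ge0).
\end{equation}
\end{theorem}

\begin{proof}
Cylinders of length less than $n$ are finite unions of cylinders of length $n$. By \eqref{eq:LY}, $\cL^n$ is bounded, and it maps the unit ball to within $Ce^{-\kappa n}$ of a bounded subset of a finite-dimensional space. Nussbaum's formula \cite{Nu} gives the bound on the essential spectral radius. For general $\chi$, each $e_u$ is multiplied by $\exp(iS_{|u|}\chi(u\,\cdot))$, whose norm $|\cdot|_\theta$ is bounded uniformly in $u$. The same argument applies.

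Since $\cL$ contracts $L^1(\nu)$, it has no eigenvalue outside the closed unit disc and no Jordan block on the unit circle. Since it preserves $\int\cdot\,d\nu$, the number $1$ is in its spectrum. It remains to show that $1$ is simple and is the only eigenvalue of modulus one. Then \eqref{eq:gap} holds with $\xi=\lim\cL^n1\ge0$.

Let $\nu(E)>0$ and $\ve>0$. By martingale convergence and Lemma~\ref{lem:Y}, there is a long word $w$ with $\nu([w]\smallsetminus E)\le\ve\nu[w]\le C\ve G(w)$. Put $n=|w|+N(\delta)$ and let $j\in\{n,n+1\}$. On $Y\cap\{\cL^j\one_E=0\}$, the bound \eqref{eq:lower} gives $\cL^j\one_{[w]\smallsetminus E}\ge cG(w)$. Integrating,
\begin{equation}\label{eq:cover}
\nu(Y\cap\{\cL^j\one_E=0\})\le C\ve\qquad(j=n,\,n+1).
\end{equation}

Now let $\cL f=\zeta f$ with $|\zeta|=1$ and $f\ne0$. Then $\cL^j|f|\ge|f|$, and the two sides have the same integral, so they are equal. Hence, for almost every $y$, all nonzero terms in the sum $\cL^jf(y)$ have the argument of $\zeta^jf(y)$. Choose a short arc $I$ of the unit circle such that $E=\{f\ne0,\ f/|f|\in I\}$ has positive measure. By \eqref{eq:cover}, outside a subset of $Y$ of measure $C\ve$, we have $f\neq0$, and both $\zeta^nf/|f|$ and $\zeta^{n+1}f/|f|$ lie in $I$.

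As $\ve$ and $|I|$ are arbitrarily small, $\zeta=1$, and $f$ is nonzero with constant argument almost everywhere on $Y$. So $f\mapsto\int_Yf\,d\nu$ is injective on the eigenspace, which is therefore one-dimensional.
\end{proof}

By density, $\cL^nf\to\xi\int f\,d\nu$ in $L^1(\nu)$ for every $f\in L^1(\nu)$.

\section{The Measure $\mu_g$}\label{sec:measure}

The measure $\mu^+=\xi\nu$ is shift invariant. Let $\mu$ be its extension to $X$, and let $\mu_g=\pi_*\mu$. In this section we prove Theorem~\ref{thm:map}.

\subsection{Pressure and uniqueness}

\begin{proposition}\label{prop:unique}
For every real H\"older $\psi$ on $X$, the pressure of $\hat g+t\psi$ is analytic in $t$ near $0$. The measure $\mu$ is the unique equilibrium state of $\hat g$. Moreover $\sup_nZ_n<\infty$, $\mu[w]\le CG(w)$ for all $w\in L$, and $\mu$ has full support.
\end{proposition}

\begin{proof}
By Sinai's lemma we may take $\psi$ one-sided. The operators $\cL_t=\cL(e^{t\psi}\,\cdot)$ depend analytically on $t$, by Lemma~\ref{lem:norms}. For small real $t$, Theorem~\ref{thm:gap} and perturbation theory give a simple leading eigenvalue $\lambda_t>0$. It is analytic, satisfies $\lambda_0=1$ and $\lambda_0'=\int\psi\,d\mu$, and
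\[
\int e^{tS_n\psi}\,d\nu=\int\cL_t^n1\,d\nu\asymp\lambda_t^n .
\]

Let $Z_n(t)$ be the sum $Z_n$ for the potential $g^++t\psi$. Let $Z^\ell_n(t)$ be the part of it coming from long words, with $Z_0^\ell(t)=1$. Split each word after its last long prefix. For small $t$, \eqref{eq:short} gives
\begin{equation}\label{eq:renewal}
Z_n(t)\le C\sum_{j=0}^ne^{-c(n-j)/2}Z_j^\ell(t).
\end{equation}
By \eqref{eq:lower} and Lemma~\ref{lem:nu}, $cZ^\ell_j(t)\le\int e^{tS_j\psi}\,d\nu\le CZ_j(t)$. Hence $Z_n(t)\asymp\lambda_t^n$, and the pressure equals $\log\lambda_t$. For $t=0$ we get $Z_n\le C$. Then $\cL^n1\le C$, so $\xi\le C$ and $\mu[w]\le CG(w)$.

Since $X$ is a subshift, $\hat g$ has an equilibrium state $m$. For any such $m$, the variational principle gives $\log\lambda_t\ge t\int\psi\,dm$ for small $t$ of both signs. So $\int\psi\,dm=\int\psi\,d\mu$. Taking for $\psi$ the indicators of cylinders, we get $m=\mu$.

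Finally, $\limsup_jZ_j^\ell(0)>0$, by \eqref{eq:renewal} and $Z_n\ge1$. Given $v$, Corollary~\ref{cor:glue}(b) and \eqref{eq:lower} give $N$ and $c(v)>0$ with $\nu(\sigma^{-j-N}[v])\ge c(v)Z^\ell_j(0)$ for all $j\ge1$. The left side tends to $\mu[v]$ by \eqref{eq:gap}. Thus $\mu[v]>0$.
\end{proof}

\begin{lemma}\label{lem:regular}
$\mu(X')=1$.
\end{lemma}

\begin{proof}
For $u\in L_k$, the set $A_u\cap\cN_\ve(\cS_1)$ is covered by $C$ sets of diameter $C(\ve+\Lambda^{-k})$. Indeed, a u-strip is uniformly transverse to s-arcs and to $\cS_0$. Fix $m$, then take $\ve$ small and $k$ large. By \eqref{eq:small}, this set meets $M_v$ for at most $Cm$ words $v\in L_m$. Hence $\mu(\pi^{-1}\cS_1)\le CZ_k\,mG_m\le CmG_m$, which tends to $0$ as $m\to\infty$. The same argument applies to $\cS_{-1}$.
\end{proof}

So $(T,\mu_g)$ is isomorphic to $(\sigma,\mu)$. Every invariant measure on $M'$ lifts to $X$ with the same entropy. Therefore, under \eqref{eq:standing}, $\mu_g$ is the unique maximizer of $h_m(T)+\int g\,dm$ among measures carried by $M'$, and the maximum is $P_*(g)$. If $P_*(g)>\beta(g)$, then Lemma~\ref{lem:singular} shows that $\mu_g$ is the unique equilibrium state on $M$. It has full support, because every open set contains a cell $T^kM_w$. Proposition~\ref{prop:unique} also gives (iii).

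\subsection{Exponential mixing and Bernoulli property}

\begin{proposition}\label{prop:mixing}
For all $n,m,k\ge0$,
\[
\sum_{u\in L_n}\sum_{v\in L_m}\big|\mu([u]\cap\sigma^{-n-k}[v])-\mu[u]\mu[v]\big|\le C\vartheta^k .
\]
\end{proposition}

\begin{proof}
Let $f_u=\cL^n(\xi\one_{[u]})$. By \eqref{eq:gap}, the sum is at most
\[
\sum_u\big\|\cL^kf_u-\mu[u]\xi\big\|_{L^1(\nu)}\le C\vartheta^k\sum_u\|f_u\|.
\]
Expanding $\xi$ in cylinders, it suffices to show that $\sum_u\|\cL^n(\one_{[w]}\one_{[u]})\|\le C\omega(w)$ for all $w$. If $|w|\ge n$, there is only one term, and \eqref{eq:LY} applies. If $|w|<n$, the sum runs over the words $u$ starting with $w$. By \eqref{eq:LY} it is at most $CG(w)Z_{n-|w|}\le C\omega(w)$.
\end{proof}

Thus the generating partition into letters is weak Bernoulli, and $\mu$ is Bernoulli by \cite{FO}. This completes (i). The lift of a piecewise $\alpha$-H\"older function $\psi$ is uniformly within $C\Lambda^{-\alpha k}|\psi|_{C^\alpha}$ of a function of $x_{-k},\dots,x_k$. Taking $k=\lfloor n/4\rfloor$ in this approximation and using Proposition~\ref{prop:mixing}, we obtain (ii).

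\subsection{Measure of neighbourhoods of singular sets}

\begin{proof}[Proof of Theorem~\ref{thm:map}(iv)]
Put $\ve_m=\exp(-m^22^{s_0m})$. We first claim:
\begin{equation}\label{eq:ball}
\text{a set of diameter $C\ve_m$ meets $M_w$ or $A_w$ for only $e^{o(m)}$ words $w\in L_m$.}
\end{equation}
Take two points of the set with the same first $j\le m$ letters, and let $\ell_i=-\log d(T^ix,T^ix')$. By (B4), $\ell_{i+1}\ge\ell_i/2-C$ always, and $\ell_{i+1}\ge\ell_i-C$ if $|\vf(T^{i+1}x)|\le\vf_0$. So $\ell_j\ge2^{-s_0(m+n_0)}\ell_0-Cm$, which tends to infinity with $m$. For fixed $N$ and large $m$, we can thus apply \eqref{eq:small} every $N$ steps. This leaves at most $(KN)^{m/N+1}$ words. Together with its time reversal, this proves \eqref{eq:ball}.

Let $m$ be large and $\ve=\ve_m^{8m}$. We split the points $x\in M'\cap\cN_\ve(\cS_1)$ into two cases.

\emph{Case 1: $\cos\vf(T^jx)\ge\ve_m$ for $2\le j\le m$.} Fix $k$ with $\Lambda^{-k}\le\ve$, and fix the preceding word $u\in L_k$. As in Lemma~\ref{lem:regular}, $x$ lies in one of $C$ sets of diameter $C\ve$. By \eqref{eq:ball} there are $e^{o(m)}$ choices for the first $m$ letters. Once these are fixed, (B4) confines $T^mx$ to a set of diameter $C\ve^{1/2}(C/\ve_m)^m\le\ve_m$. So there are $e^{o(m)}$ choices for the next $m$ letters too. This case has measure at most $e^{o(m)}Z_kG_m^2$.

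\emph{Case 2: there is a first $j\in[2,m]$ with $\cos\vf(T^jx)<\ve_m$.} By (B4), $y=Tx$ is within $C\ve^{1/2}$ of $\cS_{-1}$. This set is a finite union of u-arcs and horizontal lines. Fix $j$, the word $w$ formed by the letters at times $1,\dots,j-1$, the sign of $\vf(T^jx)$, and the arc or line near $y$.

Two such points $y_1,y_2$ lie in one future cell $B$ of depth $j-1$. If the segment $y_1y_2$ is nondecreasing, put $y_1'=y_1$. Otherwise their $\vf$-coordinates differ by at most $C\ve^{1/2}$, and we slide $y_1$ along an s-arc in $B$ to the point $y_1'$ level with $y_2$. In both cases $y_1'y_2$ is a nondecreasing segment in $B$. By (B4), $d(T^{j-1}y_1,T^{j-1}y_1')\le\ve_m$. So the image of this segment under $T^{j-1}$ is a u-arc with both endpoints $C\ve_m$-close to the same line of $\cS_0$. By (B1), both the arc and the segment have length at most $C\ve_m$.

Hence $Tx$ and $T^jx$ are each confined to a set of diameter $C\ve_m$. By \eqref{eq:ball}, there are $e^{o(m)}$ choices for the $m$ letters before $w$ and the $m$ letters after it. This case has measure at most $e^{o(m)}\sum_{j\le m}Z_{j-1}G_m^2$.

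Altogether, $\mu_g(\cN_\ve(\cS_1))\le e^{2m\beta'(g)+o(m)}$ when $|\log\ve|=8m^32^{s_0m}$. Since $\beta'(g)\le\beta(g)$ and $P_*(g)=0$, this gives the bound for $\cS_1\supset\cS_0$. If $x$ is $\ve$-close to $\cS_k$ with $k\geq1$, then by (B4) some $T^ix$ with $0\le i<k$ is $C\ve^{2^{-k}}$-close to $\cS_1$. So the bound holds for all $k\ge0$, and for $k<0$ by time reversal. If $\gamma>1$, it implies that $\log d(\cdot,\cS_{\pm1})$ is integrable.
\end{proof}

\section{The Billiard Flow}\label{sec:flow}

Theorem~\ref{thm:flow} follows from two propositions. In the first one, \eqref{eq:standing} is not assumed.

\begin{proposition}\label{prop:hyp}
Let $F$ be H\"older on $Q\times\mathbb S^1$, and let $g(x)=\int_0^{\tau(x)}F(\phi_tx)\,dt$. If $\beta(g)\ge0$, then $P_*(g)>0$.
\end{proposition}

\begin{proposition}\label{prop:bernoulli}
For every hyperbolic piecewise H\"older $g$, the suspension $\bar\mu_g$ of $\mu_g$ is Bernoulli for the flow.
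\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
The potentials $g=\int_0^\tau(f\circ\phi_t-p)\,dt$ are piecewise H\"older by (B4). Since $\tau_{\min}\le\tau\le\tau_{\max}$, exactly one $p\in\R$ gives $P_*(g)=0$. By Proposition~\ref{prop:hyp}, this $g$ is hyperbolic. Every flow invariant probability measure is the suspension $\bar m$ of a $T$-invariant one $m$. By Abramov's formula,
\[
h_{\bar m}(\phi_1)+\int f\,d\bar m-p=\frac{h_m(T)+\int g\,dm}{\int\tau\,dm}.
\]
By Theorem~\ref{thm:map}, this is nonpositive and vanishes only for $m=\mu_g$. The measure $\bar\mu_g$ has full support because $\mu_g$ does, and it is Bernoulli by Proposition~\ref{prop:bernoulli}.
\end{proof}

\subsection{Hyperbolicity of flow potentials}

We build many disjoint branches that follow an orbit with large Birkhoff sums. This scheme is used for one-dimensional maps in \cite{IR,LR}. In our setting an unstable curve is folded at grazing collisions, but it stays connected because the flow is continuous.

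By finite horizon there are $\vf_*<\vf_1<\pi/2$ and $t_*$ such that every orbit has a collision with $|\vf|\le\vf_*$ in each time interval of length $t_*-1$. Let $M^\circ=\{|\vf|\le\vf_1\}$. The flow is continuous, and it is transverse to $M$ away from $\cS_0$. So every point of $M^\circ$ has a rectangular neighbourhood on which there is a continuous map
\[
H(x)=\phi_{t(x)}(x)\in M^\circ,\qquad\text{with $t(\cdot)$ continuous and }\tau_{\min}\le t(x)\le t_* .
\]
Fix finitely many such maps whose domains cover $M^\circ$, and call them \emph{hops}. A hop comprises at most $n_*=\lceil t_*/\tau_{\min}\rceil$ collisions.

The function $g_H(x)=\int_0^{t(x)}F(\phi_sx)\,ds$ is continuous. On each component of the domain minus $\cS_{n_*}$, it is a Birkhoff sum of $g$, and so is uniformly H\"older by (B4). Horizontal and vertical segments in the domain meet $\cS_{n_*}$ in boundedly many points. Hence $g_H$ is H\"older on the whole rectangle. This is the only step that needs $g$ to come from the flow.

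We now fix constants, in this order. Let $c_0$ be given by Lemma~\ref{lem:glue} for $\vf_1$, and put
\[
c_1=\min\Big\{\frac12,\frac{c_0}{2+2a_1}\Big\},\qquad A=\log_2\frac1{c_1},\qquad\ve=\frac{\log\Lambda}{4A}.
\]
Choose $m$ with $K(mn_*)^2\le e^{\ve m}$. Choose $\delta_*<\min\{\delta_{mn_*},\vf_1-\vf_*\}$ so small that each closed $\delta_*$-ball centred in $M^\circ$ lies in the domain of a hop.

A \emph{chain} of length $n$ consists of a closed straight u-arc $J\subset M^\circ$ and hops $H_0,\dots,H_{n-1}$ with the following property. For $0\le j\le n$, the map $\Psi_j=H_{j-1}\circ\dots\circ H_0$ is defined on $J$, and $\diam\Psi_jJ\le\delta_*$. The chain is \emph{ripe} if $\diam\Psi_nJ\ge\delta_*/2$. Part (a) of the next lemma is a quantitative form of Kato's continuum-wise expansivity \cite{Ka}.

\begin{lemma}\label{lem:chain}
There are $C,C_1,\rho>0$ such that the following hold for all chains.
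\begin{enumerate}
\item[(a)] $\diam\Psi_jJ\le C\Lambda^{-(n-j)/2}$. For $j\le j'\le n$, the oscillation on $J$ of $\sum_{j\le l<j'}g_{H_l}\circ\Psi_l$ is at most $C_1$.
\item[(b)] If the chain is ripe, the path $\Psi_nJ$ has a u-flat subpath of diameter at least $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
All but countably many points of $J$ have no grazing collision in the future. Consider such points. The letters read during $m$ consecutive hops form a word $w$ of length at most $mn_*$, and $B_w$ meets the set $\Psi_jJ$ at which these hops start. By \eqref{eq:small} there are at most $K(mn_*)^2\le e^{\ve m}$ such words. So at most $Ce^{\ve k}$ words are read during $k$ consecutive hops, and they have length at least $k$. Taking closures and using Lemma~\ref{lem:shape}, we obtain two covers.
\begin{itemize}
\item If $j+k\le n$, then $\Psi_jJ$ is covered by $Ce^{\ve k}$ s-strips of width $C\Lambda^{-k}$.
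\item For every $k\ge1$, $\Psi_jJ$ is covered by $Ce^{\ve k}$ u-strips of width $C\Lambda^{-k}$. For $j\ge k$ these come from past cells. For $j<k$ they come from the u-arcs $T^{|w|}(J\cap B_w)$, or from $J$ itself if $j=0$.
\end{itemize}
With $k=n-j$, the connected set $\Psi_jJ$ is covered by $Ce^{2\ve k}$ closed sets of diameter $C\Lambda^{-k}$. This gives the first part of (a). The second part follows because the functions $g_H$ are H\"older.

For (b), note that a bounded set $E$ lies in a u-strip of width $\eta$ as soon as each pair of its points does. Indeed, one can use the u-function
\[
h(\vf)=\sup_{(r',\vf')\in E}\big\{r'-\eta+\min\big(a_0(\vf-\vf'),a_1(\vf-\vf')\big)\big\}.
\]
Cover $\Psi_nJ$ by $q\le Ce^{\ve k}$ u-strips of width $\eta=C\Lambda^{-k}$, and put $\rho=\frac12\delta_*(Ce^{\ve k})^{-A}$. Since $\ve A<\log\Lambda$, we can fix $k$ so that $\eta\le c_0\rho/2$.

Let $\Gamma$ be a subpath of diameter $D\ge\rho$ that is not u-flat. Two of its points lie in no common u-strip of width $c_0D$. Since $\eta+(1+a_1)c_1D\le c_0D$, no strip of our cover meets both of the closed balls of radius $c_1D$ about these points. So one of the balls meets at most half of the strips that meet $\Gamma$. This ball contains a subpath of $\Gamma$ of diameter $c_1D$.

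Start from $\Psi_nJ$ and repeat this step. The number of strips meeting the subpath is halved each time and stays at least one. So we reach a u-flat subpath after $i\le\log_2q$ steps. Throughout, the diameter is at least $\frac12\delta_*c_1^i\ge\rho$.
\end{proof}

\emph{Cutting times.} Fix $R$ with $C\Lambda^{-R/2}<\delta_*/4$, where $C$ is as in (a). Consider a chain of length $n$ with $\diam\Psi_nJ\ge\delta_*/4$, and an endpoint $z$ of $J$. For $j\ge n$, choose a hop $H_j$ whose domain contains the closed $\delta_*$-ball about $\Psi_jz$. Let $J_j$ be the largest subarc of $J$ with endpoint $z$ that forms a chain with $H_0,\dots,H_{j-1}$.

Call $j>n$ a \emph{cutting time} if $J_j\ne J_{j-1}$. In that case $\diam\Psi_jJ_j=\delta_*$. By (a), $\diam\Psi_jJ_{j+R}<\delta_*/4$ for all $j\ge n$. This has two consequences. First, a cutting time occurs within $R$ steps after $n$, and within $R$ steps after each cutting time. Second, if $j$ is a cutting time, both $J_j$ and $\overline{J_j\smallsetminus J_{j+R}}$ give ripe chains of length $j$.

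\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
\emph{Step 1.} There is $C_2$ such that, for every $t_0$, some s-flat path $\Gamma'$ of diameter at least $\rho$ satisfies
\begin{equation}\label{eq:target}
\int_0^tF(\phi_sx)\,ds\ge-C_2\qquad(x\in\Gamma',\ 0\le t\le t_0).
\end{equation}

To see this, note that for each $n$ there is $y\in M$ with $S_jg(y)\ge-1$ for all $j\le n$. Otherwise every orbit splits into blocks of length at most $n$ with sum below $-1$, and then $\beta(g)\le-1/n$.

Take $n$ large. Within time $t_*$ of the end of this orbit segment there is a collision $y'$ with $|\vf|\le\vf_*$. Apply the time reversal of the cutting procedure to a straight s-arc of length $\delta_*$ with endpoint $y'$. At some cutting time, the backward orbit of $y'$ is at a point $\phi_sy$ with $0\le s\le Rt_*$. The final path of this reversed chain contains $\phi_sy$. By (b), it has an s-flat subpath $\Gamma'$ of diameter at least $\rho$.

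By (a), the integral of $F$ along the orbit of any $x\in\Gamma'$, up to any hop of this chain, is within $C_1$ of the corresponding integral for $\phi_sy$. The latter is bounded below independently of $n$. Hops have bounded duration, and their number tends to infinity with $n$. This proves \eqref{eq:target}.

\emph{Step 2.} There is $C_3$ with the following property. For every $q\ge1$, each ripe chain, with arc $J$ and length $n$, has $q$ ripe \emph{children}. These extend its sequence of hops, and their arcs are subarcs of $J$ with disjoint interiors. Each child has length $j\le n+2qR$ and satisfies
\[
\sum_{n\le l<j}g_{H_l}\circ\Psi_l\ge-C_3\quad\text{on its arc.}
\]

Indeed, take $\Gamma'$ from Step 1 with $t_0=2qRt_*$. By (b) and Lemma~\ref{lem:glue}, there is $z\in J$ with $T^N\Psi_nz\in\Gamma'$, where $N$ depends only on $\rho$. So the integrals of $F$ along the orbit of $\Psi_nz$, up to time $t_0$, are at least $-C_2-N\tau_{\max}\sup|F|$.

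One of the two subarcs of $J$ with endpoint $z$ has $\Psi_n$-image of diameter at least $\delta_*/4$. Apply the cutting procedure to it, and select $q$ cutting times $j\le n+2qR$ at mutual distances at least $R$. The arcs $\overline{J_j\smallsetminus J_{j+R}}$ are the children. The lower bound follows from (a) applied to $J_j$, which contains $z$. The resulting constant $C_3$ does not depend on $q$.

\emph{Step 3.} Fix $q>e^{C_3}$. Start from a straight u-arc $W\subset M^\circ$ of length $\delta_*$, viewed as a ripe chain of length $0$. After $d$ generations we have $q^d$ ripe chains, of lengths $n\le2qRd$, whose arcs have disjoint interiors. On each arc, away from finitely many points, $\Psi_n$ is locally an iterate $T^l$ with $l\le2qRdn_*$ and $S_lg\ge-C_3d$. The image of each arc has length at least $\delta_*/2$. Therefore
\[
\frac{\delta_*}2\,q^de^{-C_3d}\le\sum_{l\le2qRdn_*}\ \sum_{B\in\cM_0^l}|T^l(W\cap B)|\,\sup_Be^{S_lg}.
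\]
The lengths $|T^l(W\cap B)|$ are uniformly bounded. Letting $d\to\infty$ gives $P_*(g)>0$.
\end{proof}

\subsection{Bernoulli property of the flow}

We verify Ornstein's very weak Bernoulli condition by coupling along stable sets, in the spirit of \cite{OW,CH}. We return to the setting of Sections~\ref{sec:operator} and~\ref{sec:measure}. The flow $(\phi_t,\bar\mu_g)$ is isomorphic to the suspension of $(X,\sigma,\mu)$ under $\hat\tau$.

\begin{lemma}\label{lem:aperiodic}
If $b\in\R\smallsetminus\{0\}$, no measurable $k:X\to\mathbb S^1$ satisfies $k\circ\sigma=e^{ib\hat\tau}k$ $\mu$-almost everywhere.
\end{lemma}

\begin{proof}
Suppose $k$ exists. By Lusin's theorem it is continuous on a compact set of measure greater than $1/2$. Let $X_0\subset X'$ be the full measure set of points that visit this set with frequency greater than $1/2$ in both time directions, and along whose orbits the equation holds. Any two points of $X_0$ have infinitely many common visits in each direction. Hence, for $x,x'\in X_0$,
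\[
\frac{k(x')}{k(x)}=\exp\Big(ib\sum_{n\ge0}\big(\hat\tau(\sigma^nx)-\hat\tau(\sigma^nx')\big)\Big)
\]
if they have the same future. If they have the same past, the formula holds with $-\sum_{n<0}$ in place of $\sum_{n\ge0}$.

Let $l$ be large. Write sequences as $pzq$, where the word $z$ occupies the positions $-l,\dots,l$. By Proposition~\ref{prop:mixing}, the joint law of $(p,q)$ is close in total variation to the product of its marginals. So for some $z$, the set $\{(p,q):pzq\in X_0\}$ has positive product measure. The marginals have no atoms, since $\mu[w]\le CG_{|w|}$. By the Cauchy--Schwarz inequality, there are $p_1\ne p_2$ and $q_1\ne q_2$ such that all four points $x^{ij}=p_izq_j$ lie in $X_0$. Multiplying the four ratios gives $e^{ib\Delta}=1$, where
\[
\Delta=\sum_{n\in\Z}\big(\hat\tau(\sigma^nx^{11})-\hat\tau(\sigma^nx^{12})-\hat\tau(\sigma^nx^{21})+\hat\tau(\sigma^nx^{22})\big).
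\]

Points of $M'$ with the same future lie on one stable manifold, and similarly for the past \cite[Chapter~4]{CM}. So the points $\pi(x^{ij})$ are the corners of a nondegenerate quadrilateral $D$ with stable and unstable sides, of diameter at most $C\Lambda^{-l}$. Integrate the identity $d\tau=\pm(T^*(\sin\vf\,dr)-\sin\vf\,dr)$ along the iterates of the sides, and apply Stokes' formula. This gives $|\Delta|=\int_D\cos\vf\,dr\,d\vf$, as in \cite[Lemma~6.40]{CM}. For large $l$ we get $0<|b\Delta|<2\pi$, a contradiction.
\end{proof}

By Sinai's lemma, $\hat\tau$ is cohomologous to H\"older functions $\tau^+$ and $\tau^-$ that depend only on $(x_n)_{n\ge0}$ and on $(x_n)_{n\le0}$, respectively. Replacing them by long Birkhoff averages makes them positive. The three suspension flows are topologically conjugate.

Let $\tilde\sigma(y,s)=(\sigma y,s-\tau^+(y))$ on $X^+\times\R$. For $s+t\ge0$, let $p_t(y,s)$ be the point of the forward $\tilde\sigma$-orbit of $(y,s+t)$ that lies in $\{(y',s'):0\le s'<\tau^+(y')\}$. In the next lemma, the mass on $\{s<-t\}$ is discarded.

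\begin{lemma}\label{lem:exact}
If $\Phi\in L^1(\nu\times ds)$ has integral zero, then the image of $\Phi\,d\nu\,ds$ under $p_t$ tends to zero in total variation as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\tilde\cL$ be the transfer operator of $\tilde\sigma$ on $L^1(\nu\times ds)$. We have $p_t\circ\tilde\sigma=p_t$ wherever both sides are defined. So the conclusion holds for coboundaries $\Phi-\tilde\cL\Phi$. By the Hahn--Banach theorem, it suffices to show that a bounded function $\Theta$ annihilating all coboundaries is constant.

For real $b\ne0$, let $\cL_b=\cL(e^{ib\tau^+}\cdot)$. Suppose $\cL_bf=f$ with $f\ne0$. As in Theorem~\ref{thm:gap}, $\cL|f|=|f|$, so $|f|$ is a multiple of $\xi$. Equality in the triangle inequality shows that $k=f/|f|$ satisfies $k\circ\sigma=e^{ib\tau^+}k$ $\mu^+$-almost everywhere. Since $\tau^+$ is cohomologous to $\hat\tau$, this contradicts Lemma~\ref{lem:aperiodic}. By Theorem~\ref{thm:gap}, $1-\cL_b$ is therefore invertible on $\cB$, and its inverse is smooth in $b\neq0$.

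For $\psi\in\cB$ and $\chi\in C_c^\infty(\R\smallsetminus\{0\})$, the function
\[
\Phi(\cdot,s)=\int\chi(b)e^{ibs}(1-\cL_b)^{-1}\psi\,db
\]
lies in $L^1(\nu\times ds)$. It satisfies $(\Phi-\tilde\cL\Phi)(y,s)=\psi(y)\int\chi(b)e^{ibs}\,db$. These Fourier transforms are dense among the functions in $L^1(\R)$ of integral zero. So $\Theta$ does not depend on $s$, and hence $\Theta\circ\sigma=\Theta$. Then $\int\Theta f\,d\nu=\int\Theta\,\cL^nf\,d\nu\to\int\Theta\xi\,d\nu\int f\,d\nu$ for all $f\in L^1(\nu)$. Thus $\Theta$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bernoulli}]
In the suspension under $\tau^-$, let $\cF$ be the $\sigma$-algebra generated by $(x_n)_{n\le0}$ and the vertical coordinate $s$. Let $\alpha_k$ be the finite partition according to $x_{-k},\dots,x_0$ and $\lfloor2^ks\rfloor$. These partitions increase with $k$, their boundaries have measure zero, and together with their iterates they generate. By Ornstein's theorems (see \cite[Theorems~4.1 and~4.2]{CH}), it suffices to show that each $\alpha=\alpha_k$ is very weak Bernoulli for $\phi_1$.

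For two measures, let $\bar d_n$ be the infimum, over couplings, of the expected fraction of times $j\in\{1,\dots,n\}$ at which the two orbits lie in different elements of $\alpha$. The whole past of $\alpha$ is $\cF$-measurable, and $\bar d_n$ is convex. So it is enough to prove that $\bar d_n(m,\bar\mu_g)\to0$ for almost every conditional measure $m$ of $\bar\mu_g$ given $\cF$.

Under $m$, the sequence $x$ has the law of $\mu$ conditioned on its past. By Proposition~\ref{prop:mixing} and the Borel--Cantelli lemma, for almost every past, the conditional law of $(x_n)_{n\ge l}$ tends to $\mu^+$ in total variation as $l\to\infty$. Fix $\eta>0$, and take $l$ so large that the distance is less than $\eta$.

Let $m_\eta$ be the law of $\phi_u\zeta$, where $\zeta$ has law $m$ and $u$ is independent and uniform in $[0,\eta]$. In the suspension under $\tau^+$, represent this point as $(\sigma^lx,s)$ with $s\in\R$. Because of $u$, the law of $((x_n)_{n\ge l},s)$ is absolutely continuous with respect to $\nu\times ds$, apart from a mass at most $\eta$. The corresponding law for $\bar\mu_g$ is absolutely continuous.

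By Lemma~\ref{lem:exact}, we can couple $m_\eta$ and $\bar\mu_g$ so that, with probability at least $1-2\eta$, the two points have the same image under $p_t$ for some large $t$. Their forward orbits are then asymptotic. Call the second point $\zeta'$. For large $j$, the points $\phi_j\zeta$ and $\phi_j\zeta'$ can then lie in different elements of $\alpha$ only if $\phi_j\zeta'$ belongs to
\[
E_\eta=\bigcup_{0\le u\le\eta}\phi_u\big(\cN_\eta(\partial\alpha)\big).
\]
By invariance of $\bar\mu_g$, we get $\limsup_n\bar d_n(m,\bar\mu_g)\le2\eta+\bar\mu_g(E_\eta)$. The right side tends to $0$ with $\eta$.
\end{proof}

\section{A Smooth Potential with Two Equilibrium States}\label{sec:example}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Take any finite horizon table and a shortest segment joining two of its scatterers in the plane. This segment is an orbit of period two. Add a small disc $D$ tangent to it at its midpoint. Choose coordinates so that the segment is on the horizontal axis and $D$ lies below it, touching it at the origin. The new table has finite horizon. The orbit now has period four for $T$, with two grazing collisions $x_\pm$.

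Let $U$ be a small neighbourhood of $\{x_+,x_-\}$. Let $\psi:M\to[0,1]$ be smooth, supported in $U$, with $\psi(x_\pm)=1$. No orbit visits $U$ at two consecutive times, so $\beta(\psi)=1/2$.

We claim that if $x\in U\cap M'$, then $T^2x$ or $T^{-2}x$ is outside $U$. By symmetry, suppose that the collision point of $x$ is at the top of $D$ or to its right. To the left of the origin, the tangent line to $D$ at this point does not go below the axis. One of the two free flights adjacent to $x$ lies on the left, strictly above this line. Follow it away from $D$, forward or backward in time. It reaches the left scatterer above the axis while rising. The normal there points upward, so the trajectory keeps rising after the reflection and misses $D$. This proves the claim.

So a regular orbit visits $U$ at most twice in any five consecutive collisions, and $\beta'(\psi)\le2/5$. The continuous function $t\mapsto P_*(t\psi)-t/2$ is positive at $0$, and it is at most $h_*-t/10$ for $t\ge0$. It therefore vanishes at some $t>0$. For $g=t\psi$ we have
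\[
P_*(g)=\beta(g)=t/2>\beta'(g).
\]
Sections~\ref{sec:count}--\ref{sec:measure} give a Bernoulli measure on $M'$ with $h_m(T)+\int g\,dm=t/2$, and no measure on $M'$ has a larger value. The measure on the grazing periodic orbit has the same value. By Lemma~\ref{lem:singular}, no measure on $M\smallsetminus M'$ has a larger one. So both measures are equilibrium states.
\end{proof}

\begin{thebibliography}{BCD}
\bibitem[AS]{AS} A.~Arbieto and D.~Smania, \emph{Transfer operators and atomic decomposition}, arXiv:1903.06943.
\bibitem[BCD]{BCD} V.~Baladi, J.~Carrand and M.~Demers, \emph{Measure of maximal entropy for finite horizon Sinai billiard flows}, arXiv:2209.00982.
\bibitem[BD]{BD} V.~Baladi and M.~Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. 33 (2020), 381--449.
\bibitem[Bo]{Bo} R.~Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
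\bibitem[Ca1]{Ca1} J.~Carrand, \emph{A family of natural equilibrium measures for Sinai billiard flows}, arXiv:2208.14444.
\bibitem[Ca2]{Ca2} J.~Carrand, \emph{A direct proof of the existence of MME for finite horizon Sinai billiards}, arXiv:2403.13626.
\bibitem[Ch]{Ch} N.~Chernov, \emph{Sinai billiards under small external forces}, Ann. Henri Poincar\'e 2 (2001), 197--236.
\bibitem[CH]{CH} N.~Chernov and C.~Haskell, \emph{Nonuniformly hyperbolic K-systems are Bernoulli}, Ergodic Theory Dynam. Systems 16 (1996), 19--44.
\bibitem[CM]{CM} N.~Chernov and R.~Markarian, \emph{Chaotic billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.
\bibitem[Cl]{Cl} V.~Climenhaga, \emph{Specification and towers in shift spaces}, arXiv:1502.00931.
\bibitem[CD]{CD} V.~Climenhaga and J.~Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.
\bibitem[DK]{DK} M.~Demers and A.~Korepanov, \emph{Rates of mixing for the measure of maximal entropy of dispersing billiard maps}, Proc. Lond. Math. Soc. 128 (2024).
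\bibitem[DL]{DL} M.~Demers and C.~Liverani, \emph{Recent progress in the application of transfer operators to dispersing billiards}, arXiv:2606.10155.
\bibitem[FO]{FO} N.~Friedman and D.~Ornstein, \emph{On isomorphism of weak Bernoulli transformations}, Adv. Math. 5 (1970), 365--394.
\bibitem[IR]{IR} I.~Inoquio-Renteria and J.~Rivera-Letelier, \emph{A characterization of hyperbolic potentials of rational maps}, arXiv:1109.0646.
\bibitem[Ka]{Ka} H.~Kato, \emph{Continuum-wise expansive homeomorphisms}, Canad. J. Math. 45 (1993), 576--598.
\bibitem[LR]{LR} H.~Li and J.~Rivera-Letelier, \emph{Equilibrium states of weakly hyperbolic one-dimensional maps for H\"older potentials}, arXiv:1210.0521.
\bibitem[LOP]{LOP} Y.~Lima, D.~Obata and M.~Poletti, \emph{Measures of maximal entropy for non-uniformly hyperbolic maps}, preprint, 2024.
\bibitem[Nu]{Nu} R.~Nussbaum, \emph{The radius of the essential spectrum}, Duke Math. J. 37 (1970), 473--478.
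\bibitem[OW]{OW} D.~Ornstein and B.~Weiss, \emph{Geodesic flows are Bernoullian}, Israel J. Math. 14 (1973), 184--198.
\bibitem[Pat]{Pat} S.~Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. 136 (1976), 241--273.
\bibitem[Pav]{Pav} R.~Pavlov, \emph{On subshifts with slow forbidden word growth}, arXiv:1912.06315.
\end{thebibliography}

\end{document}
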